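\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{informal}{Informal theorem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{range}
\DeclareMathOperator{\diag}{diag}

\title{Stable recovery of deep random ReLU networks in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

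\begin{abstract}
We consider a fully connected network with scalar output, any fixed number of hidden layers, and widths proportional to the input dimension $d$. Its weights are independent Gaussian variables and its activation is the centered ReLU. We observe its output, possibly corrupted, at independent Gaussian inputs. We cannot choose the inputs and we do not observe the activation patterns.

We prove that all the weights of all the layers can be recovered, up to permutation and rescaling, from polynomially many examples and in polynomial time. The error on the parameters is linear in the modeling error and in the sampling noise, with a constant polynomial in $d$. For exact labels, one sample of polynomial size gives any precision $\varepsilon$ in time $\mathrm{poly}(d)\log(2/\varepsilon)$. The best previous guarantee for such networks concerned prediction only and required time $d^{\mathrm{poly}(1/\varepsilon)}$.

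The proof lifts the problem to the joint cumulants of the label and of the last recovered layer. In these tensors, the contribution of a neuron of the next layer factorizes, although its inputs are not Gaussian and the layers above it are unknown.
\end{abstract}

\section{Introduction}

\subsection{The aim of the paper}

The hidden neurons of a network can be interpreted only if the data determine them in a stable way. Malgouyres and Landsberg \cite{ML} formalized this as an inequality: up to symmetries, the error on the parameters should be at most a constant times the error on the outputs. They characterized the structured \emph{linear} networks for which it holds, and they left two problems open. The first is to bound the sample complexity for deep ReLU networks, even with an oracle for the activation patterns. The second is to compute the parameters, since their lifting gives no algorithm beyond two factors.

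These problems have been raised again since. Bona-Pellissier, Bachoc and Malgouyres \cite{BBM} point out that no algorithm was known to recover a whole deep ReLU network from a finite sample. Learning is hard for worst-case weights and even for smoothed weights \cite{CGKM,DSVhard}, so it is natural to consider random weights. Daniely, Srebro and Vardi \cite{DSV} proved that random networks of fixed depth can be predicted within $\varepsilon$ in time $d^{\mathrm{poly}(1/\varepsilon)}$. Their central open question is whether time polynomial in both $d$ and $1/\varepsilon$ is possible.

We answer these questions for Gaussian inputs, proportional widths and the centered ReLU.

\begin{informal}{\bf Stable recovery in polynomial time}

Fix the depth, and let the widths be proportional to $d$. There are a constant $C$ and an algorithm such that the following holds for all but a fraction $1/d$ of the networks. Suppose that the labels have a systematic error $\delta\le d^{-C}$ and a centered noise of level $\varsigma\le1$. From $N\ge d^C$ random examples and in time $d^CN\log(2/\varepsilon)$, the algorithm finds, with high probability, parameters $\hat\theta$ whose distance to the true parameters $\theta^*$ satisfies
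\[
\dist(\hat\theta,\theta^*)\le d^C\Bigl(\delta+\frac{\varsigma}{\sqrt N}\Bigr)+\varepsilon .
\]
\end{informal}

The formal statement is Theorem \ref{thm-main}. To our knowledge, it is the first polynomial-time guarantee for recovering, from random examples, a dense ReLU network with several hidden layers of growing width. The exponent $C$ is large and depends on the depth. We do not claim that the algorithm is practical.

\subsection{The considered deep networks}\label{sec-model}

Fix a number $L\ge1$ of hidden layers and a constant $A\ge1$. The widths are known and satisfy
\begin{equation}\label{widths}
n_0=d,\qquad d/A\le n_l\le Ad\quad(1\le l\le L),\qquad n_L\le n_{L-1}.
\end{equation}
Constant width is allowed, and every hidden layer but the last may expand. The network is
\begin{equation}\label{net}
h^0=x,\qquad z^l=W_lh^{l-1},\qquad h^l=\sigma(z^l),\qquad f(x)=\ps{a}{h^L}.
\end{equation}
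The weights are independent. The entries of $W_l$ have law $N(0,1/n_{l-1})$ and those of $a$ have law $N(0,1/n_L)$. With $Z$ a standard normal variable, the activation is
\[
\sigma(t)=c_\sigma\bigl(t_+-\EE Z_+\bigr),\qquad c_\sigma=1/\sd(Z_+).
\]
This is the Xavier model of \cite{DSV} with the ReLU normalized to mean zero and variance one. The centering keeps every neuron active on about half of the inputs, as batch normalization does at initialization. Our proof uses this property.

The constants in $\sigma$ can be moved to the next layer. Hence $f=f_{\theta^*}$ is an ordinary ReLU network with biases and with the same widths. We call a vector $\theta$ of weights and biases \emph{normalized} if the incoming weights of every hidden neuron have norm one. Any $\theta$ without a zero row can be normalized by positive rescalings, starting from the first layer, and we take $\theta^*$ normalized. We define $\dist(\theta,\theta')$ as the Euclidean distance between the normalized representatives, minimized over the permutations of the neurons in each hidden layer.

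The examples are independent copies of a pair $(x,y)$ with $x\sim N(0,I_d)$. We set
\begin{equation}\label{noise}
\delta^2=\EE\bigl(\EE[y\mid x]-f(x)\bigr)^2,\qquad \varsigma^2=\EE\Var(y\mid x).
\end{equation}
The law of $y$ given $x$ is otherwise arbitrary and may depend on the weights.

\subsection{Bibliography}

\subsubsection{Identifiability and stability}
Conditions under which a ReLU network is determined by its function are given in \cite{PL,RK,BBM,GM}. Local identifiability from a finite sample is studied in \cite{SG,BMB}, with liftings related to the one in \cite{ML}. These results are qualitative. They give neither a polynomial stability constant nor an efficient method for random examples.

\subsubsection{Learning from random examples}
For one hidden layer, moment methods recover non-degenerate weights in polynomial time \cite{JSA,Zhong,BJW,ATV}. Positive combinations of ReLUs can now be learned without non-degeneracy assumptions \cite{DDWZ,Zheng}. For deep networks, the algorithm of \cite{CKM} takes a time exponential in the number of neurons, and \cite{ABGM} treats very sparse generative networks. The closest result is \cite{DSV}. It allows any input law on the sphere and any Lipschitz activation, but it does not identify weights, and its method of polynomial approximation cannot give a polynomial dependence on $1/\varepsilon$. Random teachers of proportional width are also studied with methods from statistical physics. With a quadratic number of examples, their weights appear hard to find in experiments \cite{Barbier}.

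\subsubsection{Learning from queries}
When the inputs can be chosen, one can locate the kinks of the function directly \cite{RK,CJM,DG}. Queries also allow the recovery of deep input-convex polynomial networks \cite{Tang}. In our setting the observed inputs are all nearly orthogonal, so these methods do not apply.

\subsubsection{Origin of the tools}
Tensor initialization followed by local refinement is the scheme of \cite{Zhong}. Gaussian contractions of a spectrally truncated tensor come from \cite{MSS,SS}. The Poincar\'e estimate for the polynomials of Section \ref{sec-lift} is used, for clustering, in \cite{LL}. The fact that deeper kinks bend is the basis of \cite{PL,RK}. Signs in a shallow network are obtained from its linear part in \cite{BJW,ATV}. Removing one neuron to gain independence is the cavity method.

\subsection{Organization of the paper}

Section \ref{sec-not} gives the notation. The contributions are as follows.
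\begin{itemize}
\item Section \ref{sec-facts} shows that suitable functions of one neuron are uncorrelated with the whole network, to any polynomial precision (Proposition \ref{prop-dec}).
\item Section \ref{sec-lift} introduces the lifting and factorizes the contribution of a neuron (Theorems \ref{thm-prod} and \ref{thm-sens}).
\item Section \ref{sec-layer} recovers one layer from the previous ones. It consists of a global search, a Newton iteration, a test that rejects every spurious candidate, and a rule for the signs.
\item Section \ref{sec-stab} proves the stability inequality with a polynomial constant (Theorem \ref{thm-local}) and the main result (Theorem \ref{thm-main}).
\end{itemize}
The proofs are in Section \ref{sec-app}.

\section{Notation and summary of the hypotheses}\label{sec-not}

We always assume \eqref{widths} and \eqref{net}, with $d$ large. The constants $c,C>0$ may depend on $L$, $A$ and the exponents and orders fixed in a statement. They never depend on $d$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor and $\|\cdot\|$ for the operator norm. The contraction of a symmetric tensor $T$ with a tensor $U$ of smaller order is $T(U)$. The Hermite polynomials are $\mathrm{He}_k$, and $\phi\perp\pi$ means $\EE\phi(Z)\pi(Z)=0$.

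Unless otherwise stated, $\EE$, $\PP$, $\sd$ and $\|\cdot\|_q$ refer to the input, the weights being fixed. We use the following conventions.
\begin{itemize}
\item An event involving weights or inputs is \emph{very likely} if it has probability at least $1-\exp(-d^c)$.
\item We write $\xi\prec r$, or $\xi=O_\prec(r)$, if for each $\epsilon>0$ the event $|\xi|\le d^\epsilon r$ is very likely. All our functions have moments polynomial in $d$. So for $r\ge d^{-C}$, the bound $G(x)\prec r$ implies $\|G\|_q\prec r$.
\item $O_*(r)$ is a quantity of norm at most $Cd^{-c}r$.
\item A property holds \emph{for typical weights} if it holds for all the neurons at once, outside an event of probability $O(d^{-3/2})$.
\end{itemize}

\paragraph{Notation attached to a neuron.}
Consider a neuron $\nu=(l,j)$ with pre-activation $z=z_\nu=z^l_j$. Its \emph{row} is the $j$th row of $W_l$. Put $h=h^{l-1}$, $n=n_{l-1}$ and
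\[
\Delta=\diag(\sd h_i),\qquad X=\Delta^{-1}(h-\EE h),\qquad \Sigma=\EE XX^T .
\]
The vector $X$ is invariant under rescalings, so it is known once the lower layers are known. For $\bu=(u,u_0)\in\RR^n\times\RR$ we set $z_\bu=\ps uX+u_0$. Then $z=z_\bw$ with $\bw=(w,b)$, and $w\sim N(0,\Delta^2/n)$ given the lower layers. We put
\[
p=\Sigma w,\qquad s=\sd(z),\qquad \bw^*=\bw/s,\qquad z^*=z/s .
\]
Our goal is to find $\bw^*=(w^*,b^*)$.

To \emph{silence} $\nu$ is to replace $z_+$ by $0$ in the network. Let $H$ be the last hidden layer of the silenced network. Let $J$ be the derivative of this layer with respect to the value substituted for $z_+$, taken at $0$. We set
\[
F=\ps aH,\qquad g=\ps aJ,\qquad \alpha=\|g\|_2 .
\]
The functions $F$ and $g$ do not depend on the row of $\nu$. We call $g$ the \emph{sensitivity} of $\nu$. If $l=L$, it is the constant $c_\sigma a_j$.

\paragraph{Standard Facts.}
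Besides Bernstein's inequality and the Gaussian concentration and Poincar\'e inequalities, we use the following.
\begin{enumerate}
\item Very likely, $\|W_l\|\le C$ for all $l$ and $|a|\le2$ \cite{Ver}. Every layer is then $C$-Lipschitz in $x$.
\item A vector-valued polynomial of bounded degree in Gaussian variables is $\prec$ its $L^2$ norm (hypercontractivity, \cite{Janson}). In particular, if $\xi$ is centered Gaussian, $T(\xi\otimes\xi)$ differs from its mean by $O_\prec(\|\Cov\xi\|\,|T|)$.
\item For symmetric $n\times n$ matrices $M_i$ and independent standard normal $\xi_i$, the probability that $\|\sum\xi_iM_i\|\ge t$ is at most $2n\exp\bigl(-t^2/(2\|\sum M_i^2\|)\bigr)$ \cite{Tropp}.
\item The least singular value of a standard Gaussian $n\times n$ matrix is below $t$ with probability at most $Ct\sqrt n$ \cite{SST}. So for typical weights, the $n_L$ singular values of $W_L$ are at least $d^{-3}$.
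\end{enumerate}
Running times count operations on real numbers, including Gaussian sampling.

\section{Facts on random networks}\label{sec-facts}

\begin{prop}\label{prop-geo}{\bf Geometry of the layers}

Let $x,x'$ be independent inputs.
\begin{enumerate}
\item[(a)] The Gram matrix of $h^l(x)/\sqrt{n_l}$ and $h^l(x')/\sqrt{n_l}$ is $I+O_\prec(d^{-1/2})$. This remains true when a neuron is silenced.
\item[(b)] Very likely, $|\nabla z_\nu(x)|\ge c$ for all $\nu$, and $\nabla h^l(x)$ has at least $cd$ singular values larger than $c$.
\item[(c)] Fix $B$ and a number $t\ge d^{-B}$. For typical weights, the probability that $|z_\nu(x)|\le t$ for some neuron is at most $d^4t$. The probability that it happens for two distinct neurons is at most $d^5t^2$.
\end{enumerate}
\end{prop}
The proof is in Section \ref{pf-geo}.

Gaussian approximations of a hidden layer have an error of a fixed polynomial order. This is not precise enough, because each layer that we peel off amplifies the error polynomially. The next proposition gives cancellations of arbitrary order.

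\begin{prop}\label{prop-dec}{\bf Decoupling}

For every $B$ there is $Q$ with the following property. Let $|\phi(t)|\le d^B(1+|t|)^q$ for some fixed $q$, and assume $\phi\perp t^k$ for $0\le k\le Q$. Each statement below holds with probability at least $1-d^{-B}$.
\begin{enumerate}
\item[(a)] If the function $\chi$ does not depend on the row of $\nu$, then $|\EE[\chi\,\phi(z)]|\le d^{-B}\|\chi\|_2$.
\item[(b)] If $\chi$ depends only on $x$ and $W_1,\dots,W_{l-1}$, and if also $\phi\perp t_+^k$ for $1\le k\le Q$, then $|\EE[\chi f\phi(z)]|\le d^{-B}\|\chi\|_2$.
\end{enumerate}
\end{prop}
The proof is in Section \ref{pf-dec}. As $B$ is arbitrary, we can apply the proposition to every entry of a tensor of fixed order and obtain the same bound for its norm.

\begin{prop}\label{prop-cov}{\bf Conditioning of the layers}

For typical weights, $cI\preceq\Cov(h^l)\preceq CI$ for $0\le l\le L$. Hence the eigenvalues of $\Delta$ and $\Sigma$ lie in $[c,C]$. Moreover $\|w\|_\infty\prec d^{-1/2}$, $s-1\prec d^{-1/2}$ and $b\prec d^{-1/4}$.
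\end{prop}
The proof is in Section \ref{pf-cov}. From now on, when we study layer $l$, we condition on typical lower layers.

\section{The tensorial lifting of a ReLU neuron}\label{sec-lift}

For a function $G$ of the input, consider the formal power series in $v\in\RR^n$
\[
\Lambda(v)=\log\EE e^{\ps vX},\qquad \EE_v[G]=\EE\bigl[G\,e^{\ps vX-\Lambda(v)}\bigr].
\]
Their $k$th derivatives at $0$ are symmetric tensors, denoted $\Lambda_k$ and $T_k[G]$. Thus $T_k[G]$ is the joint cumulant of $G$ and $k$ copies of $X$, and $T_k[f]$ can be estimated from the data. We write $\Cov_v$ for the covariance associated with $\EE_v$ and $\partial_u$ for the derivative in $v$ along $u$. Estimates on series are meant for each coefficient, up to any fixed order.

\begin{prop}\label{prop-ten}{\bf Dimension-free bounds}

For $k\ge1$, we have $|T_k[G]|\le C\sd(G)$, $|\Lambda_{k+1}(u)|\le C|u|$ and $|\Lambda_k|\le C\sqrt d$. If a tensor $T$ does not depend on the row of $\nu$, then $T(w^{\otimes m})\prec d^{-m/4}|T|$.
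\end{prop}
The proof is in Section \ref{pf-ten}. It shows in particular that the series
\[
\mu(v)=\partial_w\Lambda(v)=\ps pv+\tfrac12\Lambda_3(w\otimes v\otimes v)+\cdots
\]
has bounded coefficients. Its nonlinear terms need not be small, since $X$ is not Gaussian.

\begin{thm}\label{thm-prod}{\bf Product formula}

Let $G$ not depend on the row of $\nu$. Let $|\phi(t)|\le d^C(1+|t|)^C$, and assume that $\EE|Z^k\phi(Z)|$ is bounded uniformly in $d$ for each $k\ge0$. Put $U(t)=\EE\phi(t+Z)$. For typical weights,
\[
\EE_v[G\,\phi(z)]=\EE_v[G]\;U(\mu(v))+O_*(\|G\|_4),\qquad \partial_w\mu=1+O_*(1).
\]
\end{thm}
The proof is in Section \ref{pf-prod}.

We apply this with $G=g$ and write $\gamma(v)=\EE_v[g]$. The mean of $g$ is very small for some neurons, and we must recover all of them. The next theorem provides a direction $Y$ in which the signal is never small.

\begin{thm}\label{thm-sens}{\bf Sensitivity of an inner neuron}

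For typical weights and $l<L$, the following holds.
\begin{enumerate}
\item[(a)] We have $\alpha\ge cd^{-1/2}$, $\|g\|_8\prec d^{-1/2}$, $\sd(g)\le Cd^{-1/2}$ and $\|f-F-gz_+\|_2=O_*(\alpha)$.
\item[(b)] There are a vector $Y$, which does not depend on the row of $\nu$, and a number $\beta\ge cd^{-1/2}$ such that
\[
|Y|\le C,\qquad \partial_Y\gamma(v)=\beta+O_*(d^{-1/2}),\qquad \|\Lambda_3(Y)\|=O_*(1).
\]
\item[(c)] We have $\|T_2[F]\|\prec d^{-1/2}$.
\end{enumerate}
\end{thm}
The proof is in Section \ref{pf-sens}.

If $l=L$, then $f-F=gz_+$ exactly, and $d^{-3}\le|a_j|\le1/4$ for typical weights. Let $S(t)=\EE(t+Z)_+$. The two theorems give, in every layer,
\begin{equation}\label{lift}
\EE_v[f-F]=\gamma(v)\,S(\mu(v))+O_*(\alpha),\qquad \|f-F\|_2\le C\alpha,\qquad d^{-3}\le\alpha\le1 .
\end{equation}
The norm bound uses Theorem \ref{thm-prod} with $G=g^2$. Proposition \ref{prop-ten} also gives
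\begin{equation}\label{cross}
\partial_w\gamma=O_*(\alpha),\qquad \partial_Y\mu=\partial_w\partial_Y\Lambda=O_*(1).
\end{equation}
We write $S_k=S^{(k)}(0)$. We have $S_1=1/2$. Since $S''$ is the Gaussian density, $S_k\ne0$ for even $k$ and $S_k=0$ for odd $k\ge3$.

\section{Recovery of one layer (error free case)}\label{sec-layer}

In this section the layers below $l$ are known and expectations are computed exactly. Section \ref{pf-main} removes both assumptions.

\subsection{Separating a neuron from the rest of the network}

We work with a label $f^\circ$. If $l<L$, it is $f$. If $l=L$, some output weights are much smaller than others, and we first remove the large ones. Write
\[
f=\text{constant}+\sum_ic_i(z_i^*)_+,\qquad c_i=c_\sigma a_is_i ,
\]
where the index $i$ runs over the last hidden layer. Let $\Pi$ be the $L^2$ projection on the affine functions of $X$. For a power of two $t$, we set
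\begin{equation}\label{deflate}
f^\circ=(I-\Pi)\Bigl(f-\frac12\sum_{|c_i|>t}c_i|z_i^*|\Bigr)=(I-\Pi)\sum_{|c_i|\le t}a_i\sigma(z_i).
\end{equation}
The first expression does not require the signs of the $z_i^*$. In statements about the neuron $(L,j)$, we take the $t$ for which $t/2<|c_j|\le t$.

In all cases, we call $R=f^\circ-(f-F)$ the \emph{rest}. Fix an order $K\ge11$. Let $P_\tau$ be the spectral projector of the quadratic form $u\mapsto\sum_{k=1}^K|T_k[f^\circ](u)|^2$ on the eigenvalues at most $\tau^2$. Then
\begin{equation}\label{filter}
|T_k[f^\circ](u)|\le\tau|u|\qquad\text{for }u\in\ran P_\tau,\ 1\le k\le K .
\end{equation}

\begin{prop}\label{prop-rest}{\bf The projector almost preserves the neuron}

For typical weights, $T_k[R](w^{\otimes m})\prec\alpha d^{1/2-m/4}$ for fixed $1\le m\le k$. For all $\tau>0$ and $q\in\{w,p\}$,
\[
|q-P_\tau q|\le C\alpha/\tau+d^{-1/5}.
\]
Moreover $P_\tau=I$ when $\tau\ge C\alpha\sqrt d$.
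\end{prop}
The proof is in Section \ref{pf-rest}.

\subsection{Global search}

A \emph{trial} with threshold $\tau$ draws $k\in\{10,11\}$ uniformly, and a tensor $\Gamma$ of order $k-2$ with independent standard normal entries. It computes an eigenvector $\hat p$ of
\[
P_\tau\,T_k[f^\circ](\Gamma)\,P_\tau
\]
for the eigenvalue of largest modulus. It returns $(u,0)$, where $u$ is proportional to $\Sigma^{-1}\hat p$ and $\ps{\Sigma u}u=1$.

\begin{thm}\label{thm-search}{\bf Every neuron is found with polynomial probability}

For every $r_0>0$ there are $C_0$ and $C$ such that the following holds for typical weights. If $C_0\alpha\le\tau\le2C_0\alpha$, a trial returns a point within $r_0$ of $\pm\bw^*$ with probability at least $d^{-C}$.
\end{thm}
The proof is in Section \ref{pf-search}.

\subsection{Local refinement}

For a large integer $Q$, fix an odd polynomial $\psi$ such that
\begin{equation}\label{psi}
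\psi\perp t^k\quad(0\le k\le Q),\qquad \psi\perp t_+^k\quad(1\le k\le Q),\qquad \EE[\psi(Z)\one_{Z>0}]=-1 .
\end{equation}
A polynomial solution exists because the functions involved are linearly independent and polynomials are dense in $L^2$. Its odd part is also a solution. We take $K=\deg\psi+2$.

Let $\Phi[G](\bu)$ be the list of the coefficients of orders $0$, $1$ and $2$ of $\Cov_v(G,\psi(z_\bu))$. It is a polynomial in $\bu$. The \emph{Newton step} with label $G$ and projector $P$ first replaces $u$ by $Pu$. It then returns $\bu+\be$, where $\be=(e,e_0)\in\ran P\times\RR$ solves the least-squares problem
\[
\text{minimize}\quad|\Phi[G](\bu)+D\Phi[G](\bu)\be|\qquad\text{subject to}\quad 2\ps{\Sigma u}e=1-\ps{\Sigma u}u .
\]

\begin{thm}\label{thm-newton}{\bf Convergence from a constant distance}

For every $B\ge1$ there are $Q$ and $r_0>0$ such that the following holds for typical weights. Let $d^{-B}\le r\le r_0$ and $|\bu-\bw^*|\le r$. Assume that
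\begin{enumerate}
\item[(i)] either $G=f^\circ$ and $P=P_\tau$ with $r^{-20}\alpha\le\tau\le2r^{-20}\alpha$,
\item[(ii)] or $G=f$, $P=I$ and $r\le d^{-1/5}$.
\end{enumerate}
Then the Newton step returns a point within $r/2$ of $\bw^*$. The same holds for $-\bw^*$.
\end{thm}
The proof is in Section \ref{pf-newton}.

\subsection{Rejecting spurious neurons}

The two previous theorems produce a list that contains every neuron of the layer. The list may contain other points, for instance linear approximations of deeper neurons. To discard them, we test whether $f$ has a kink along $\{z_\bu=0\}$.

The test uses scales $\kappa=d^{-B_0}$, $\rho=\kappa^2d^{-20}$ and $\eta=(\rho\kappa)^3$. We decompose the input as
\begin{equation}\label{smooth}
x=\sqrt{1-\rho^2}\,x_0+\rho\zeta,\qquad x_0,\zeta\text{ independent with law }N(0,I_d).
\end{equation}
The algorithm can draw $x_0$ given $x$. The cutoff
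\[
\omega(x_0)=\prod_{\nu'\text{ below layer }l}\min\Bigl(1,\Bigl(\frac{|z^*_{\nu'}(x_0)|}{2\rho d}-1\Bigr)_+\Bigr)
\]
removes the kinks that are already known. With $\Psi(t)=-(1-t^2)_+^6/12$, we set
\[
\mathcal K(\bu)=\eta^{-2}\,\EE\bigl[\omega(x_0)\,f(x)\,\Psi^{(4)}(z_\bu(x)/\eta)\,(X(x),1)\bigr]\in\RR^{n+1}.
\]
We first rescale $\bu$ so that $\ps{\Sigma u}u=1$. We \emph{accept} it if $|u_0|\le1$, if $\|u\|_\infty\le d^{-0.45}$, and if $|\mathcal K(\lambda\bu)|\ge d^{-4}$ for some $\lambda$ in a grid of $[1/2,2]$ of mesh $\eta^4$.

\begin{thm}\label{thm-test}{\bf The test is complete and sound}

There is $B_0$ such that the following holds for typical weights. Every point within $\eta^4$ of $\pm\bw^*$, for a neuron of layer $l$, is accepted. Conversely, if $\bu$ is accepted, then $u$ is within $d^{-1/4}$ of $\pm w^*$ for some neuron of layer $l$.
\end{thm}
The proof is in Section \ref{pf-test}. The converse holds for all $\bu$ at once, so it applies to candidates that depend on the weights.

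\subsection{The algorithm for one layer}\label{sec-algo}

Fix $B$ with $d^{-B}\le\eta^4$.
\begin{enumerate}
\item For each power of two $\hat\alpha\in[d^{-3},1]$, run $d^{C+1}$ trials with $\tau=C_0\hat\alpha$, where $C_0$ and $C$ are given by Theorem \ref{thm-search}.
\item From each result, run Newton steps for $r=r_0,r_0/2,\dots$ until $r<d^{-B}$. Use option (i) with $\tau=r^{-20}\hat\alpha$ while $r>d^{-1/5}$, and option (ii) afterwards. Abandon a run if a step is undefined or if it leaves a ball of large constant radius.
\item Keep the accepted points. For each of them, set $u_0=0$ and run option (ii) again, starting from $r=d^{-1/5}$.
\item Merge the points that are within $2d^{-B}$ of each other, up to sign.
\end{enumerate}
By Theorems \ref{thm-newton} and \ref{thm-test}, and because $b\prec d^{-1/4}$, every output is within $d^{-B}$ of some $\pm\bw^*$. Distinct neurons are very likely at distance at least $c$, even up to sign. If $l<L$, the algorithm therefore very likely returns each neuron exactly once. If $l=L$, its output very likely includes all the neurons with $t/2<|c_j|\le t$.

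\begin{prop}\label{prop-sign}{\bf Signs and last layer}

For every $B$ and typical weights, a polynomial-time procedure very likely returns all the vectors $\bw^*$ of layer $l$, with the correct signs and within $d^{-B}$. If $l=L$, it also returns the output layer within $d^{-B}$.
\end{prop}
The proof is in Section \ref{pf-sign}. This is the only place where we use $n_L\le n_{L-1}$.

\section{Stability guarantee}\label{sec-stab}

Section \ref{sec-layer} reaches any precision $d^{-B}$, with constants that depend on $B$. We now obtain an error that is linear in the noise at all scales. Let $\mathbb B=\{|x|\le2\sqrt d\}$. For a normalized $\theta$, let $\mathcal T_\theta$ be the space of the perturbations $\dot\theta$ that move the incoming weight vector of each hidden neuron orthogonally to itself. This condition removes the rescalings.

\begin{prop}\label{prop-fisher}{\bf Polynomial lower bound on the Jacobian}

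There is $C_1$ such that, for typical weights and all $\dot\theta\in\mathcal T_{\theta^*}$,
\[
\bigl\|\one_{\mathbb B}\ps{\nabla_\theta f_{\theta^*}}{\dot\theta}\bigr\|_2\ge d^{-C_1}|\dot\theta| .
\]
\end{prop}
The proof is in Section \ref{pf-fisher}. A first consequence is the stability inequality of \cite{ML} near the true parameters. We write $\|G\|_N^2=N^{-1}\sum_{i:\,x_i\in\mathbb B}G(x_i,y_i)^2$.

\begin{thm}\label{thm-local}{\bf Local stability on a sample}

There is $C$ such that, for typical weights and $N\ge d^C$, the following holds with probability at least $1-1/d$. For all $\theta,\theta'$ within distance $d^{-C}$ of $\theta^*$,
\[
\dist(\theta,\theta')\le d^C\bigl(\|y-f_\theta\|_N+\|y-f_{\theta'}\|_N\bigr).
\]
\end{thm}
The proof is in Section \ref{pf-local}. The next theorem needs no starting point.

\begin{thm}\label{thm-main}{\bf Stable recovery in polynomial time}

For all $L$ and $A$ there are constants $C$, $d_0$ and a randomized algorithm with the following property. Let $d\ge d_0$, let the widths satisfy \eqref{widths}, and draw the network \eqref{net}. With probability at least $1-1/d$ over the weights, the following holds for every $\varepsilon\in(0,1)$, every $N\ge d^C$, and every law of the labels with $\delta\le d^{-C}$ and $\varsigma\le1$.

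Given the widths, $\varepsilon$ and $N$ examples, the algorithm performs at most $d^CN\log(2/\varepsilon)$ operations. With probability at least $1-1/d$, it returns a ReLU network $\hat\theta$ with the same widths such that
\[
\dist(\hat\theta,\theta^*)+\|f_{\hat\theta}-f\|_2\le d^C\Bigl(\delta+\frac{\varsigma}{\sqrt N}\Bigr)+\varepsilon .
\]
\end{thm}
The proof is in Section \ref{pf-main}.

\section{Conclusion and perspectives}

For most networks of the family \eqref{net}, random examples determine all the hidden neurons stably, and these neurons can be computed in polynomial time. Three questions remain open.

The first concerns the uncentered ReLU without biases. Some of its deep neurons are rarely active, so the uniform conditioning of Proposition \ref{prop-cov} is lost, and our proof does not cover it. The question of \cite{DSV} also remains open for arbitrary input laws and widths.

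The second is the exponent. We lose a polynomial factor at each layer and have not tried to optimize it. We do not know whether the exponent can be made independent of $L$.

The third is whether gradient descent can achieve the same recovery.

\section{Appendices}\label{sec-app}

\subsection{Proof of Proposition \ref{prop-geo}}\label{pf-geo}

(a) The claim is clear for $l=0$. Given layer $l-1$, the pairs $(h^l_j(x),h^l_j(x'))$ are independent and subgaussian. Their second moment matrix is a function of the previous Gram matrix. This function is smooth near $I$ and fixes $I$, since $\EE\sigma(Z)=0$ and $\EE\sigma(Z)^2=1$. Bernstein's inequality gives the induction step. Silencing a neuron changes the Gram matrix of its layer by $O_\prec(1/d)$.

(b) Let $M=\nabla h^{l-1}(x)$. Assume $|M|^2\ge cd$, which is true for $l=1$. Since $\|M\|\le C$, Standard Fact 2 gives $|\nabla z^l_j|^2=|M|^2/n+O_\prec(d^{-1/2})\ge c$. Very likely a third of the neurons of layer $l$ are active, so $|\nabla h^l|^2\ge cd$. Together with $\|\nabla h^l\|\le C$, this gives the claim on the singular values.

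(c) Reveal the rows in order. Given the input and the earlier rows, $z_\nu(x)$ is Gaussian, with a variance that is very likely at least $1/2$. Averaged over the weights, the two probabilities are thus at most $Cdt$ and $Cd^2t^2$. We conclude by Markov's inequality.\qed

\subsection{Proof of Proposition \ref{prop-dec}}\label{pf-dec}

We begin with a Gaussian expansion. Let $\Gamma_0$ be a $2\times2$ covariance matrix with $\|\Gamma_0-I\|\le1/2$, and let $G$ have norm $\|G\|$ in $L^2(N(0,\Gamma_0)^{\otimes m})$. For symmetric $E$ with $\|E\|\le c/\sqrt m$,
\begin{equation}\label{gauss}
\int G\,dN(0,\Gamma_0+E)^{\otimes m}=\sum_{k\ge0}\pi_k(E),\qquad|\pi_k(E)|\le C\|G\|\,(C\sqrt m\,\|E\|)^k,
\end{equation}
where $\pi_k$ is a homogeneous polynomial of degree $k$. Indeed, the likelihood ratio is holomorphic in $E$. With $E'=\Gamma_0^{-1/2}E\Gamma_0^{-1/2}$, its squared $L^2$ norm is $\det(I-E'\overline{E'})^{-m/2}$. This is bounded for complex $E$ with $\|E\|\le2c/\sqrt m$, and Cauchy's estimates give \eqref{gauss}. Note that the term of degree $k$ of the likelihood ratio is a polynomial of degree at most $2k$ in the integration variable.

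(a) Let $x'$ be an independent input, and use primes for values at $x'$. Let $\mathbf E$ denote the average over the row of $\nu$. Then
\[
\mathbf E\,(\EE[\chi\phi(z)])^2=\EE\bigl[\chi\chi'\;\mathbf E\,\phi(z)\phi(z')\bigr].
\]
By Proposition \ref{prop-geo}(a), the covariance matrix of $(z,z')$ under $\mathbf E$ is very likely within $d^{-1/3}$ of $I$. The other pairs $(x,x')$ contribute at most $\exp(-d^c)\|\chi\|_2^2$, by the Cauchy--Schwarz inequality. For the good pairs, apply \eqref{gauss} with $m=1$ and $\Gamma_0=I$. The terms with $2k\le Q$ vanish by orthogonality, so
\begin{equation}\label{pair}
|\mathbf E\,\phi(z)\phi(z')|\le Cd^{2B-Q/6}.
\end{equation}
Markov's inequality proves (a) when $Q$ is large. The bound \eqref{pair} also holds for two different functions satisfying the hypotheses on $\phi$.

(b) If $l=L$, then $f=F+gz_+$, and we apply (a) to $\phi$ and $t_+\phi$. Let $l<L$. We compute the second moment over the row of $\nu$ and over $W_{l+1}$, the other weights being fixed and of bounded norm.

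The product $f(x)f(x')$ is a function of the $m=n_{l+1}$ pairs $(z^{l+1}_i(x),z^{l+1}_i(x'))$. Under $W_{l+1}$, these pairs are independent with covariance $\Gamma_0+E$. Here $\Gamma_0$ is the Gram matrix of the silenced layer $l$, which is very likely close to $I$, and
\[
E=n_l^{-1}(\xi\xi^T-\xi_0\xi_0^T),\qquad\xi=(\sigma(z),\sigma(z')),\qquad\xi_0=(\sigma(0),\sigma(0)).
\]
The $L^2$ norm of the product under $\Gamma_0$ is at most $Cd$. Very likely $|z|,|z'|\le d^{1/10}$, and then $\sqrt m\|E\|\le Cd^{-3/10}$.

Truncate \eqref{gauss} at order $k_0$. Up to an error $Cd^{1-3k_0/10}$, the average of $f(x)f(x')$ over $W_{l+1}$ is a polynomial of degree at most $2k_0$ in $(z_+,z'_+)$. Its coefficients are at most $Cd$ and do not depend on the row of $\nu$. The functions $\phi$ and $t_+^i\phi$, for $1\le i\le2k_0$, are orthogonal to the polynomials of degree at most $Q-2k_0$. So \eqref{pair}, with $Q-2k_0$ in place of $Q$, applies to each monomial. Treating the unlikely events as in (a), we bound the second moment of $\EE[\chi f\phi(z)]$ by
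\[
Cd^{2B+1}\bigl(d^{-3k_0/10}+d^{-(Q-2k_0)/6}\bigr)\|\chi\|_2^2 .
\]
Choose $k_0$, then $Q$, and apply Markov's inequality.\qed

\subsection{Proof of Proposition \ref{prop-cov}}\label{pf-cov}

The upper bound is the Poincar\'e inequality. Proposition \ref{prop-geo}(a) gives $|\EE h|^2/n\prec d^{-1/2}$ and $\tr\Cov(h)/n=1+O_\prec(d^{-1/2})$. The estimates on $w$, $s$ and $b$ then follow from Standard Fact 2.

For a fixed polynomial $\phi$, the second moment of $\EE\phi(z)-\EE\phi(Z)$ over the row is $O_\prec(d^{-1/2})$, again by Proposition \ref{prop-geo}(a). So $\EE\phi(z)=\EE\phi(Z)+O_\prec(d^{-1/4})$. For a fixed $\phi$ of polynomial growth, we apply Proposition \ref{prop-dec}(a) to the remainder of its Hermite expansion and get $\EE\phi(z)=\EE\phi(Z)+O_*(1)$.

Take a large even $k$, so that $\EE\sigma(Z)\mathrm{He}_k(Z)=c_\sigma S_k\ne0$, and put $\xi_j=\mathrm{He}_k(z^l_j)$. By Proposition \ref{prop-dec}(a), the off-diagonal entries of $\Cov(h^l,\xi)$ and $\Cov(\xi)$ are $O(d^{-2})$. Their diagonal entries are $c_\sigma S_k+O_*(1)$ and $k!+O_*(1)$. Hence, for every $e$,
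\[
c|e|^2\le\bigl|\Cov(\ps e{h^l},\ps e\xi)\bigr|\le C|e|\,\sd\ps e{h^l}.
\]
This is the lower bound.\qed

\subsection{Proof of Proposition \ref{prop-ten}}\label{pf-ten}

Let $\mathcal A_k(X)$ be the $k$th derivative at $v=0$ of $e^{\ps vX-\Lambda(v)}$. It has mean zero for $k\ge1$. For a symmetric tensor $U$, we have $\partial_{X_i}\ps U{\mathcal A_k}=k\ps{U(e_i)}{\mathcal A_{k-1}}$, where $(e_i)$ is the canonical basis. The law of $X$ is a $C$-Lipschitz image of a Gaussian law, so it satisfies a Poincar\'e inequality with a bounded constant. Induction on $k$ gives $\|\ps U{\mathcal A_k}\|_2\le C|U|$. Since $T_k[G]=\EE[(G-\EE G)\mathcal A_k]$, the first bound follows by duality. The next two follow from $\Lambda_1=0$ and $\Lambda_{k+1}(u)=T_k[\ps uX]$. This argument applies to any centered $C$-Lipschitz function of $x$ in place of $X$.

Let $w'$ be an independent copy of $w$ and let $\mathbf E$ average over both. Then
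\[
\mathbf E|T(w^{\otimes m})|^2\le|T|^2\,|\mathbf Ew^{\otimes2m}|=|T|^2\bigl(\mathbf E\ps w{w'}^{2m}\bigr)^{1/2}\le Cd^{-m/2}|T|^2 .
\]
We conclude with Standard Fact 2.\qed

\subsection{Proof of Theorem \ref{thm-prod}}\label{pf-prod}

As formal series in $(t,v)$,
\begin{equation}\label{tilt}
\EE_v[Ge^{tz}]=\EE_{v+tw}[G]\,\exp\bigl(tb+\Lambda(v+tw)-\Lambda(v)\bigr).
\end{equation}
Proposition \ref{prop-ten} gives $\EE_{v+tw}[G]=\EE_v[G]+O_*(\|G\|_2)$, and $\partial_w^m\Lambda\prec d^{1/2-m/4}=O_*(1)$ for $m\ge3$. By Standard Fact 2, $\partial_w^2\Lambda$ is within $O_\prec(d^{-1/2})$ of its average over $w$, which is
\[
n^{-1}\EE_v|\Delta X|^2-n^{-1}|\Delta\nabla\Lambda(v)|^2 .
\]
The first term is $1+O_*(1)$, because $|\Delta X|^2/n=1+O_*(1)$ in $L^2$. A coefficient of $|\Delta\nabla\Lambda|^2$ is a sum of contractions of two cumulant tensors along one index. By Proposition \ref{prop-ten} it has norm $O(\sqrt d)$. Therefore $\partial_w\mu=\partial_w^2\Lambda=1+O_*(1)$, and
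\[
\EE_v[Ge^{tz}]=\EE_v[G]\,e^{t\mu(v)+t^2/2}+O_*(\|G\|_2).
\]
This proves the formula for polynomials $\phi$ of bounded degree with bounded coefficients.

In general, replace $\phi$ by its Hermite expansion truncated at a large fixed degree. Its coefficients are bounded by hypothesis. The relevant derivatives $U^{(k)}(0)=\EE\phi(Z)\mathrm{He}_k(Z)$ are unchanged. The remainder contributes $O_*(\|G\|_4)$, by Proposition \ref{prop-dec}(a) applied to the entries of $G\mathcal A_k$.\qed

\subsection{Proof of Theorem \ref{thm-sens}}\label{pf-sens}

For $l\le k\le L$, let $H^k$ be layer $k$ of the silenced network and $J^k$ its derivative, so that $J^l=c_\sigma e_j$. Let $W_l^0$ be $W_l$ with its $j$th row set to zero. We also use the linear analogues
\[
\bar H^k=W_k\cdots W_{l+1}W_l^0\Delta X,\qquad V^k=W_k\cdots W_{l+1}e_j .
\]
None of these vectors depends on the row of $\nu$ or on $a$.

\medskip\noindent{\bf Linearization.}
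We claim that $h^k-H^k-z_+J^k\prec d^{-1/4}$. This vector vanishes for $k=l$. The coordinates of $z_+W_{k+1}J^k$ are $O_\prec(d^{-1/2})$. The coordinates of $W_{k+1}H^k$ are conditionally independent Gaussian variables with variance close to $1$. So adding the first vector to the second changes $O_\prec(d^{1/2})$ signs. Each change creates a linearization error $O_\prec(d^{-1/2})$ in one coordinate, and the earlier error is multiplied by at most $C$. This proves the claim. Averaging over $a$ gives $f-F-gz_+\prec d^{-3/4}$. Since $|J|\le C$, we also have $g\prec d^{-1/2}$.

\medskip\noindent{\bf A law of large numbers.}
Use primes for an independent input. We claim that the Gram matrix of the six vectors
\[
H^k/\sqrt{n_k},\quad H'^k/\sqrt{n_k},\quad\bar H^k/\sqrt{n_k}\,;\qquad J^k,\quad J'^k,\quad V^k
\]
is very likely within $O_*(1)$ of a bounded deterministic matrix, which is block diagonal with two blocks of size three. We also claim that $\ps{H^k}{\bar H^k}/n_k\ge c$ and $\ps{J^k}{V^k}\ge c$.

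For $k=l$, this follows from Proposition \ref{prop-geo}(a), from $|\EE h|/\sqrt n\prec d^{-1/4}$, and from $\EE Z\sigma(Z)=c_\sigma/2$. Given layer $k$, the suitably scaled coordinates at layer $k+1$ are independent copies of
\[
\bigl(\sigma(Z_1),\ \sigma(Z_2),\ Z_3\,;\ \sigma'(Z_1)U_1,\ \sigma'(Z_2)U_2,\ U_3\bigr),
\]
where $(Z_1,Z_2,Z_3,U_1,U_2,U_3)$ is centered Gaussian and its covariance is the Gram matrix at layer $k$. Expectations of products of these coordinates are H\"older continuous in this covariance. To see it, couple two Gaussian vectors through the square roots of their covariances, and use that $Z_1$ and $Z_2$ have variance close to $1$. So we may compute as if the $U_i$ were independent of the $Z_i$. The two blocks then remain orthogonal. By Gaussian integration by parts, the two inner products above are multiplied by $c_\sigma/2$ and by $(c_\sigma/2)\,n_{k+1}/n_k$. Concentration of independent sums completes the induction.

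At the last step we also have $\EE[\sigma'(Z_1)Z_3]=c_\sigma(2\pi)^{-1/2}\EE[Z_1Z_3]\ge c$. Hence there are deterministic numbers $b_1\ge c$ and $b_2$ such that, very likely,
\begin{equation}\label{lln}
\sum_iJ_iV^L_i\bar H^L_i=b_1+O_*(1),\qquad\ps J{J'}=b_2+O_*(1),\qquad|J|\ge c .
\end{equation}

\medskip\noindent{\bf The variance of $g$.}
We have $\tr\Cov J\le C$ and $|\Cov J|^2\le\EE(\ps J{J'}-b_2)^2=O_*(1)$. Standard Fact 2 gives $\sd(g)^2=\ps{\Cov(J)a}a\le C/d$.

\medskip\noindent{\bf The direction $Y$.}
Put $M=\sqrt d\,\diag(V^L)W_L\cdots W_{l+1}W_l^0\Delta$, with rows $M_i$, and $Y=M^Ta$. Since $\|V^L\|_\infty\prec d^{-1/2}$ and $|V^L|\le C$, we have $\|M\|\prec1$ and $|M|^2\le Cd$. So $|Y|\le C$ by Standard Fact 2. Now
\[
\partial_Y\gamma=\sum_{i,i'}a_ia_{i'}\,\partial_{M_{i'}}\EE_v[J_i].
\]
By Proposition \ref{prop-ten}, each coefficient of the array $(\partial_{M_{i'}}\EE_v[J_i])_{i,i'}$ has norm at most $C\|M\|\prec1$. So $\partial_Y\gamma$ is within $O_\prec(1/d)$ of its average over $a$, which is
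\[
n_L^{-1}\bigl(\EE_v\ps J{MX}-\ps{\EE_vJ}{M\nabla\Lambda(v)}\bigr).
\]
By \eqref{lln}, $\ps J{MX}=\sqrt d\,(b_1+O_*(1))$ in $L^2$. The coefficients of $\EE_vJ$ have bounded norm and $|\Lambda_{k+1}(u)|\le C|u|$, so the second inner product is $O_\prec(1)$. This proves the estimate on $\partial_Y\gamma$, with $\beta=b_1\sqrt d/n_L$. At $v=0$ it gives
\begin{equation}\label{T1}
cd^{-1/2}\le|T_1[g]|\le C\alpha ,
\end{equation}
which completes the proof of (a).

\medskip\noindent{\bf Operator norms.}
Given the hidden layers, $Y$ is Gaussian and $\|\Cov Y\|\prec1/d$. For a unit vector $u$, the mean square of $\Lambda_3(Y)u$ is at most $\|\Cov Y\|\,|\Lambda_3(u)|^2\prec1/d$. Standard Fact 3 gives $\|\Lambda_3(Y)\|\prec d^{-1/2}$. Finally, $T_2[F]$ is a block of the third cumulant of the Lipschitz vector $(H,X)$, contracted with $(a,0)$. The same argument proves (c).\qed

\subsection{Proof of Proposition \ref{prop-rest}}\label{pf-rest}

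We decompose $R=R_0+R_1$. If $l<L$, we take $R_0=F$ and $R_1=0$. If $l=L$, we let $R_0$ be the right side of \eqref{deflate} without the term $i=j$. In both cases:
\begin{itemize}
\item $R_0$ does not depend on the row of $\nu$ (for each of the $O(\log d)$ possible values of $t$), and $\sd(R_0)\le C\alpha\sqrt d$ by the Poincar\'e inequality;
\item $R_1=\ps{u_1}X+\text{constant}$, with $|u_1|\le C\alpha$.
\end{itemize}
Since $T_k[R_1]=\Lambda_{k+1}(u_1)$, the first claim follows from Proposition \ref{prop-ten} applied to $T_k[R_0]$ and $\Lambda_{k+1}$. The last claim follows from $\sd(f^\circ)\le C\alpha\sqrt d$.

Let $\mathcal G$ be the matrix of the quadratic form that defines $P_\tau$, and let $\mathcal G_0$ be its analogue for $R_0$. Then $\tr\mathcal G_0\le C\alpha^2d$. The vector $q$ is Gaussian, independent of $\mathcal G_0$, with covariance at most $CI/d$. Let $q'$ be obtained from $q$ by removing its components on the top $\lceil\sqrt d\rceil$ eigenvectors of $\mathcal G_0$. Then $q-q'\prec d^{-1/4}$. The remaining eigenvalues are at most $C\alpha^2\sqrt d$, so Standard Fact 2 gives
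\[
\ps{\mathcal G_0q'}{q'}\le C\alpha^2+O_\prec(\alpha^2d^{-1/4}).
\]
As $\sd(f^\circ-R_0)\le C\alpha$, we get $\ps{\mathcal Gq'}{q'}\le C\alpha^2$. Hence $|q'-P_\tau q'|\le C\alpha/\tau$.\qed

\subsection{Proof of Theorem \ref{thm-search}}\label{pf-search}

By Proposition \ref{prop-rest}, \eqref{lift}, \eqref{cross} and $\partial_w\mu=1+O_*(1)$,
\begin{equation}\label{eight}
\partial_w^8\EE_v[f^\circ]=\gamma(v)\,S^{(8)}(\mu(v))+O_*(\alpha).
\end{equation}
The Hessian of $S^{(8)}(\mu)$ at $0$ is $S_{10}pp^T+S_9\Lambda_3(w)=S_{10}pp^T$. Fix a small constant $\vartheta>0$.
\begin{itemize}
\item If $\sd(g)\le\vartheta\alpha$, then $\gamma=\EE g+O(\vartheta\alpha)$ and $|\EE g|\ge\alpha/2$. So $T_{10}[f^\circ](w^{\otimes8})=S_{10}(\EE g)pp^T+O(\vartheta\alpha)$.
\item Otherwise $l<L$, and $\beta\ge c\vartheta\alpha$ by Theorem \ref{thm-sens}. Differentiating \eqref{eight} along $Y$ gives $T_{11}[f^\circ](w^{\otimes8}\otimes Y)=S_{10}\beta pp^T+O_*(\alpha)$.
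\end{itemize}
In both cases there are $k\in\{10,11\}$ and a unit tensor $U$ such that
\[
T_k[f^\circ](U)=\lambda_0\bigl(pp^T+O(\vartheta)\bigr),\qquad|\lambda_0|\ge c\vartheta\alpha .
\]
Choose $C_0$ so that Proposition \ref{prop-rest} gives $|p-P_\tau p|\le\vartheta$.

Write $\Gamma=\xi U+\Gamma'$, where $\xi$ is standard normal and independent of $\Gamma'$. By \eqref{filter} and Standard Fact 3, we have $\|P_\tau T_k[f^\circ](\Gamma')P_\tau\|\le C\tau\sqrt{\log d}$ with probability at least $1/2$. For any constant $C'$, we have $\xi\ge C'\sqrt{\log d}$ with probability at least $d^{-C'^2}$. Take $C'$ large in terms of $\vartheta$ and $C_0$. On these two events, the matrix of the trial, divided by $\xi\lambda_0$, is within $O(\vartheta)$ of $pp^T$ in operator norm. Its leading unit eigenvector is then within $O(\vartheta)$ of $\pm p/|p|$. Since $\Sigma$ is well conditioned and $b\prec d^{-1/4}$, it suffices to take $\vartheta$ small in terms of $r_0$.\qed

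\subsection{Proof of Theorem \ref{thm-newton}}\label{pf-newton}

Since $\psi$ is odd, the step commutes with $\bu\mapsto-\bu$, so we only treat $\bw^*$. If $P\ne I$, Proposition \ref{prop-rest} shows that $r\ge cd^{-1/40}$. In all cases it therefore gives $|w^*-Pw^*|\le Cr^2$. From now on, $\bu$ is the point after projection. It lies in $\mathcal V=\ran P\times\RR$, within $2r$ of $\bw^*$.

In case (ii) we put $R=F$. In both cases $\Phi[G]=\Phi[R]+\Phi^1$, where $\Phi^1=\Phi[f-F]$. Also $\sd(R)\le C$, and
\begin{equation}\label{restfilter}
|T_k[R](u')|\le Cr^{-20}\alpha|u'|\qquad\text{for }u'\in\ran P,\ 1\le k\le K .
\end{equation}
This follows from \eqref{filter} and \eqref{lift} in case (i), and from $r^{-20}\alpha\ge d$ in case (ii).

For any label $G'$ we have $\EE_v[G'e^{tz_\bu}]=\EE_{v+tu}[G']\,\EE_v[e^{tz_\bu}]$. Applying $\psi(\partial_t)$ at $t=0$ gives
\begin{equation}\label{leibniz}
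\Cov_v(G',\psi(z_\bu))=\sum_{m\ge1}\frac1{m!}\;\partial_u^m\EE_v[G']\;\EE_v[\psi^{(m)}(z_\bu)] .
\end{equation}
Hence, on bounded sets, $\Phi[G']$ and its first two derivatives are $O(\sd G')$, the derivatives being measured in operator norm. For $\Phi^1$ they are $O(\alpha)$. Put $B_1=2B+4$, so that $d^{-B_1}\le\alpha r^2$.

\medskip\noindent{\bf Step 1: $\Phi[R](\bu)$ and the restriction of $D\Phi[R](\bu)$ to $\mathcal V$ are $O(\alpha r^2)$.}

Let $r'=r+d^{-1/3}$, so that $|\bu-\bw|\le Cr'$. Choose integers $m_0$ and $m_1$, depending only on $B$, such that $|T_k[R](w^{\otimes m_0})|\le d^{-B_1}$ and $r'^{\,m_1}\le Cr^{22}$. The first choice is possible by Propositions \ref{prop-ten} and \ref{prop-rest}. Consider the term $m$ of \eqref{leibniz} with $G'=R$.

Suppose $m>m_0+m_1$. In the first factor, keep one copy of $u$ and expand the others as $w+(u-w)$. The terms with at least $m_0$ copies of $w$ are $O(d^{-B_1})$. The other terms have at least $m_1$ copies of $u-w$, so they are $O(r^{-20}\alpha r'^{\,m_1})=O(\alpha r^2)$ by \eqref{restfilter}. The same bound holds for the derivative of this factor along a unit vector of $\mathcal V$, which replaces the copy that we kept. The second factor and its derivative are bounded.

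Suppose $m\le m_0+m_1$. The first factor and its derivative along $\mathcal V$ are $O(\min(1,r^{-20}\alpha))$. In the second factor, expand
\[
\psi^{(m)}(z_\bu)=\sum_i\psi^{(m+i)}(z)\,z_{\bu-\bw}^i/i! .
\]
The polynomial $\psi^{(m+i)}$ is orthogonal to all polynomials of degree at most $Q-m-i$. We apply Proposition \ref{prop-dec}(a) to the monomials in $X$ of degree at most $m_1+2$. If $Q$ is large, the terms with $i\le m_1$ and their derivatives contribute $O(d^{-B_1})$, uniformly in $\bu$. The other terms and their derivatives are $O(r'^{\,m_1})$ in $L^2$. The product is again $O(\alpha r^2)$.

\medskip\noindent{\bf Step 2: $\Phi^1(\bw^*)=O(d^{-B_1})$.}

Expand $\psi(z/s)=\sum_i(1/s-1)^iz^i\psi^{(i)}(z)/i!$. The terms with $i>3B_1$ contribute $O(d^{-B_1})$. Integration by parts shows that $t^i\psi^{(i)}$ satisfies the two orthogonality conditions of \eqref{psi} with $Q-2i$ in place of $Q$. There is no boundary term at $0$, because of the factor $t^i$. For $i\le3B_1$, we can thus apply Proposition \ref{prop-dec}(b) to the moments containing $f$, and part (a) to those containing $F$ or no label.

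\medskip\noindent{\bf Step 3: $|D\Phi^1(\bw)\be|\ge c\alpha|\be|$ whenever $\ps pe=0$.}

Let $|\be|=1$. We may replace $f-F$ by $gz_+$ at a cost $O_*(\alpha)$, and $\EE_v[\psi'(z)z_\be]=O_*(1)$ by Proposition \ref{prop-dec}(a). Up to $O_*(\alpha)$, the vector $D\Phi^1(\bw)\be$ therefore consists of the coefficients of order at most $2$ of
\[
\EE_v[gz_+\psi'(z)z_\be]=(\partial_e+\partial_e\Lambda+e_0)\,\EE_v[gz_+\psi'(z)] .
\]
We apply Theorem \ref{thm-prod} to $\phi=t_+\psi'$. Gaussian integration by parts and \eqref{psi} give
\[
U^{(k)}(0)=\EE[\psi'(Z)Z_+\mathrm{He}_k(Z)]=-\mathrm{He}_k(0)\,\EE[\psi(Z)\one_{Z>0}]=\mathrm{He}_k(0)\qquad(k\le3).
\]
So $U(t)=e^{-t^2/2}$ to order $3$. The series above is then $e^{-\mu^2/2}\Theta+O_*(\alpha)$ to order $2$, where
\[
\Theta=\partial_e\gamma+\gamma\xi,\qquad\xi=e_0+\partial_e\Lambda-\mu\,\partial_e\mu,\qquad\xi(0)=e_0,\qquad\nabla\xi(0)=\Sigma e .
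\]
The series $e^{\mu^2/2}$ has bounded coefficients. It thus suffices to show that the coefficients of $\Theta$ of order at most $2$ have total norm at least $c\alpha$.

If $\sd(g)\le\vartheta\alpha$, then $(\nabla\Theta(0),\Theta(0))=(\EE g)(\Sigma e,e_0)+O(\vartheta\alpha)$. We fix $\vartheta$ small enough for this to give the result. Otherwise $l<L$ and $c\alpha\le\beta\le C\alpha$. By Theorem \ref{thm-sens}(b) and \eqref{cross}, we have $\partial_Y\xi=\ps Y{\Sigma e}+O_*(1)$ to order $1$. Up to errors $O_*(\alpha)$, it follows that
\begin{align*}
\partial_Y^2\Theta(0)&=2\beta\ps Y{\Sigma e},\\
\nabla\partial_Y\Theta(0)&=\beta\,\Sigma e+\ps Y{\Sigma e}\nabla\gamma(0),\\
\partial_Y\Theta(0)&=\beta e_0+\ps Y{\Sigma e}\gamma(0).
\end{align*}
This triangular system bounds successively $\alpha\ps Y{\Sigma e}$, $\alpha\Sigma e$ and $\alpha e_0$ by a constant times the coefficients of $\Theta$, plus $O_*(\alpha)$. The result follows.

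\medskip\noindent{\bf Step 4: the Newton step.}

The vector $\bw^*-\bu$ is within $O(r^2)$ of $\mathcal V$, and it satisfies the linear constraint up to $O(r^2)$. Projecting it and adding a multiple of $(u,0)$ gives a feasible $\be^*=\bw^*-\bu+O(r^2)$. By Steps 1 and 2 and Taylor's formula for $\Phi^1$, the objective at $\be^*$ is $O(\alpha r^2)$. So the minimizer $\be$ satisfies
\[
|D\Phi[G](\bu)(\be-\be^*)|\le C\alpha r^2,\qquad\ps{\Sigma u}{e-e^*}=0 .
\]
On $\mathcal V$ we have $D\Phi[G](\bu)=D\Phi^1(\bw)+O(\alpha r')$. Also $\Sigma u=p+O(r')$. If $r_0$ is small, Step 3 gives $|\be-\be^*|\le Cr^2$. The new point is within $Cr^2\le r/2$ of $\bw^*$.\qed

\subsection{Proof of Theorem \ref{thm-test}}\label{pf-test}

The following lemma gives the uniformity in $\bu$. Let $m=\lceil\log^2d\rceil$.

\begin{lem}\label{lem-grad}
For every $B$ there is $B'$ such that the following holds for typical weights. Let $0\le k'<k\le L$. Let $e\in\RR^{n_k}$ and $e'\in\RR^{n_{k'}}$ have norm at most $d^B$, and assume that at least $m$ coordinates of $e$ have modulus at least $d^{-B}$. Then
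\[
\PP\Bigl(\bigl|\nabla\bigl(\ps e{h^k}+\ps{e'}{h^{k'}}\bigr)\bigr|\le d^{-B'}\Bigr)\le\exp(-c\log^2d).
\]
\end{lem}

\begin{proof}
Take $B'=2B+4$ and independent inputs $x_1,\dots,x_m$. Let $\mathcal E$ be the event that, for some admissible $(e,e')$, the gradient is at most $d^{-B'}$ at all these inputs. We show that $\mathcal E$ has probability at most $\exp(-c\log^4d)$ over the weights and the inputs. This bounds the $m$th moment, over the weights, of the supremum in $(e,e')$ of the probability in the lemma. Markov's inequality then concludes.

The \emph{pattern} of a neuron of layer $k$ is the vector in $\{0,1\}^m$ recording where it is active. Condition on the inputs and the lower layers. The patterns are then independent. Each one is the sign pattern of a Gaussian vector whose covariance is very likely $I+o(1)$ in operator norm. Comparing densities, each pattern has probability at most $(2/3)^m$.

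Let $q$ be a large constant. A subspace of dimension less than $q$ contains at most $2^q$ points of $\{0,1\}^m$. So the probability that some $m$ neurons have patterns of rank less than $q$ is at most
\[
n_k^m\,m^q\,\bigl(2^q(2/3)^m\bigr)^{m-q}\le\exp(-c\log^4d).
\]
Discard this event, and condition also on the vectors $z^k(x_i)$. The restriction of $W_k$ to the orthogonal complement $E$ of the vectors $h^{k-1}(x_i)$ is still Gaussian.

Fix $(e,e')$ in a $d^{-B'}$-net of the admissible pairs. There are $q$ neurons $j$ with $|e_j|\ge d^{-B}$, and $q$ inputs $x_i$, whose $q\times q$ pattern matrix $(\pi_{ij})$ is invertible. Its least singular value is bounded below in terms of $q$. Fix the other rows of $W_k$. At the selected inputs, the gradient is a fixed vector plus
\[
c_\sigma\nabla h^{k-1}(x_i)^T\sum_j\pi_{ij}e_j\omega_j ,
\]
where $\omega_j$ is the projection of row $j$ on $E$. The joint covariance of the $q$ sums is at least $d^{-2B-2}I$ on $E^q$. By Proposition \ref{prop-geo}(b), each $\nabla h^{k-1}(x_i)^T$ very likely has $cd$ singular values larger than $c$ on $E$, with $c$ independent of $q$. So the $q$ gradients are all $O(d^{-B'})$ with probability at most $(Cd^{-B-3})^{cqd}$.

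The net has at most $(Cd^{3B+4})^{2Ad}$ points, and the gradients are very likely $C$-Lipschitz in $(e,e')$. For large $q$, a union bound completes the proof.
\end{proof}

\noindent{\bf Transversality.}
Let $\bu$ be normalized, with $|u_0|\le1$ and $\|u\|_\infty\le d^{-0.45}$. Assume that $u$ is farther than $d^{-1/4}$ from all the vectors $\pm w^*$ of layer $l$. We claim that, for a suitable $B_0$ and outside a set of inputs of probability $\exp(-c\log^2d)$,
\begin{equation}\label{transv}
|\nabla z_\bu-\lambda\nabla z_{\nu'}|\ge\kappa\qquad\text{for all }\lambda\in\RR\text{ and all }\nu'\text{ in the layers }l,\dots,L .
\end{equation}
By Proposition \ref{prop-geo}(b), it suffices to treat each $\lambda$ in a polynomially fine net of $[-C,C]$.

Suppose that $\nu'$ is in layer $l$, with weight vector $w$. Then $e=\Delta^{-1}(u-\lambda w)$ has norm at least $cd^{-1/4}$ and entries $O(d^{-0.45})$. So at least $cd^{0.4}\ge m$ of its entries exceed $1/d$ in modulus. We apply the lemma with $k=l-1$ and $e'=0$. If $l=1$, the gradient is simply $e$. The case $\lambda=0$ shows that $|\nabla z_\bu|\ge\kappa_1$, for a fixed negative power $\kappa_1$ of $d$.

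Suppose that $\nu'$ is in a layer $l'>l$. The previous bound settles the case $|\lambda|\le c\kappa_1$. Otherwise we apply the lemma with $k=l'-1$, $k'=l-1$, $e'=\Delta^{-1}u$, and $e$ equal to $-\lambda$ times the row of $\nu'$. This proves \eqref{transv}.

\medskip\noindent{\bf Soundness.}
For such a $\bu$ we show that $|\mathcal K(\bu)|\le d^{-5}$. The proof is the same for its multiples by a factor in $[1/2,2]$. We condition on $x_0$ in \eqref{smooth}, and we neglect events whose probability is smaller than every power of $d$. So we may assume \eqref{transv} at $x_0$, as well as $|x_0|\le2\sqrt d$ and $|x-x_0|\le2\rho\sqrt d$.

Call a neuron \emph{close} if $|z_{\nu'}(x_0)|\le\rho d$. The other neurons keep their signs on the ball $|x-x_0|\le2\rho\sqrt d$. If $\omega(x_0)>0$, no lower neuron is close, so $X$ and $z_\bu$ are affine on the ball. We extend the formulas that hold on the ball to all $\zeta$, at a negligible cost.

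Suppose that at most one neuron $\nu'$ is close. Then $f$ is an affine function plus a multiple of $(z_{\nu'})_+$, and $z_{\nu'}$ is affine. By \eqref{transv}, there is a direction of norm at most $1/\kappa$ along which $z_\bu$ has derivative $1$ and $z_{\nu'}$ is constant. Along it, $f\cdot(X,1)$ is a quadratic polynomial. We integrate by parts four times in this direction against the Gaussian density of width $\rho$. This bounds the conditional contribution to $\mathcal K$ by
\[
Cd\,\eta^2(\rho\kappa)^{-4}=Cd(\rho\kappa)^2 .
\]

Suppose that at least two neurons are close. By Proposition \ref{prop-geo}(c), this has probability at most $d^7\rho^2$. The constant $f(x_0)$ is treated as above. The function $f-f(x_0)$ is $C$-Lipschitz and is $O(\rho\sqrt d)$ on the ball. We integrate by parts once along $\nabla z_\bu/|\nabla z_\bu|^2$. The event $|z_\bu|\le\eta$ has conditional probability $O(\eta/(\rho\kappa))$, so the conditional contribution is at most
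\[
\eta^{-1}\cdot\frac{C\eta}{\rho\kappa}\cdot\frac{Cd}\kappa .
\]
These inputs contribute $O(d^8\rho/\kappa^2)=O(d^{-12})$ in total. So $\bu$ is rejected.

\medskip\noindent{\bf Completeness.}
Let $\bar\omega(x)=\EE[\omega(x_0)\mid x]$. It depends only on the lower layers, and $\EE(1-\bar\omega)\le8d^5\rho$. In $\mathcal K(\bw)$, we split $f$ into $F$, $gz_+$ and a remainder.

On $\{|z|\le\eta\}$ the remainder is $O(\eta)$, and it vanishes unless another pre-activation is $O(\eta)$. By Proposition \ref{prop-geo}(c), it contributes $O(d^6\eta)$. The Hermite coefficients of $\eta^{-2}\Psi^{(4)}(\cdot/\eta)$ of any fixed order are $O(\eta^3)$. So $F$ contributes $O(d^{-5})$, by Proposition \ref{prop-dec}(a) applied to the rest of the Hermite expansion.

For $gz_+$, we apply Theorem \ref{thm-prod} to $G=g\bar\omega$ and $\phi(t)=\eta^{-2}t_+\Psi^{(4)}(t/\eta)$. This function has bounded $L^1$ norm and integral $\Psi''(0)=1$. So $U$ is the Gaussian density up to $O(\eta)$, and
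\[
\mathcal K(\bw)=(2\pi)^{-1/2}\,(T_1[g],\EE g)+O_*(\alpha).
\]
We have $|T_1[g]|+|\EE g|\ge c\alpha$. This is clear if $l=L$, and it follows from \eqref{T1} and $\sd(g)\le Cd^{-1/2}$ if $l<L$. Hence $|\mathcal K(\bw)|\ge cd^{-3}$. The map $\mathcal K$ is even and $O(d^2\eta^{-3})$-Lipschitz, and $\bw=s\bw^*$. The other conditions for acceptance follow from Proposition \ref{prop-cov}.\qed

\subsection{Proof of Proposition \ref{prop-sign}}\label{pf-sign}

We run the algorithm of Section \ref{sec-algo} with a sufficiently large exponent.

\medskip\noindent{\bf Inner layers.}
The function $u\mapsto S_8\ps{T_2[f](u)}{T_9[f](u^{\otimes8})}$ is odd, homogeneous, and $C$-Lipschitz on bounded sets. By \eqref{lift}, \eqref{cross} and \eqref{eight},
\begin{align*}
T_9[f](w^{\otimes8})&=S_8T_1[g]+O_*(\alpha),\\
T_2[f](w)&=T_2[F](w)+\tfrac12T_1[g]+S_2(\EE g)\,p+O_*(\alpha).
\end{align*}
The vector $w$ is independent of $F$ and $g$. With Theorem \ref{thm-sens}, this gives
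\[
T_2[F](w)\prec d^{-1/2},\qquad\ps{T_2[F](w)}{T_1[g]}\prec d^{-3/2},\qquad\ps p{T_1[g]}\prec d^{-1}.
\]
The value of the function at $w$ is therefore $S_8^2|T_1[g]|^2/2+O_*(1/d)$, which is at least $c/d$ by \eqref{T1}. We choose the sign that makes it positive.

\medskip\noindent{\bf Last layer.}
We have $f=F+c_j(z^*)_+$. Let $k$ be even and $\bu=\pm\bw^*$. Then
\[
\frac{T_k[f](u^{\otimes k})}{T_k[(z_\bu)_+](u^{\otimes k})}=c_j+O_\prec(d^{1/2-k/4}).
\]
Indeed, $(-z)_+=z_+-z$, Proposition \ref{prop-ten} bounds the contributions of $F$ and $z$, and the denominator is $S_k+O_*(1)$ by Theorem \ref{thm-prod}. So we can compute $c_j$ to any polynomial precision, for each neuron that we have found.

For typical weights, $d^{-3}\le|c_j|\le1$ and no $|c_j|$ is within $d^{-5}$ of a power of two. We run the algorithm for $t=1,1/2,\dots$ down to $d^{-3}$. By induction, all the neurons with $|c_i|>t$ are known before round $t$, and their estimated coefficients identify them. We can thus form the label \eqref{deflate}, with an $L^2$ error that is an arbitrarily high power of $1/d$. By Proposition \ref{prop-ten}, the error on its tensors has the same order, and it is absorbed in the error terms of Sections \ref{pf-rest}--\ref{pf-newton}. Errors do not accumulate over the rounds, since the last Newton steps and the estimates of $c_j$ use the original label $f$.

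At the end we know all the $c_j$ and $\pm z_j^*$. Now
\[
f-\tfrac12\sum_jc_j|z_j^*|=\text{constant}+\tfrac12\sum_jc_jz_j^* .
\]
A linear regression on $X$ gives $\sum_jc_jw_j^*$. By Standard Fact 4, the matrix of the $w_j^*$ has least singular value at least $cd^{-3}$. Solving a linear system then gives the signs. The output bias follows from $\EE f$.\qed

\subsection{Proof of Proposition \ref{prop-fisher}}\label{pf-fisher}

Normalization multiplies pre-activations and sensitivities by factors in $[c,C]$. On $\mathbb B$, every layer has norm $O(\sqrt d)$. Let $|\dot\theta|=1$ and $D=\ps{\nabla_\theta f_{\theta^*}}{\dot\theta}$. We write $\dot\theta_\nu$, $\dot\theta_l$ and $\dot\theta_{<l}$ for the parts of $\dot\theta$ attached to the neuron $\nu$, to layer $l$ and to the lower layers. We use \eqref{smooth} with a new scale $\rho\le d^{-10}$, which is a fixed power of $d$ chosen at the end.

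On $\mathbb B$, the variation of the pre-activation of $\nu$ is
\[
\dot z=z_\be+O(\sqrt d\,|\dot\theta_{<l}|),
\]
where $z_\be$ is the direct effect of $\dot\theta_\nu$. We have $|\be|\ge c|\dot\theta_\nu|/\sqrt d$, and $|z_\be|\le C\sqrt d\,|\dot\theta_\nu|$ on $\mathbb B$. Since $\dot\theta\in\mathcal T_{\theta^*}$, the distance from $e$ to the line $\RR w$ is at least $c|e|$. Theorem \ref{thm-prod}, with $G=1$ and $\phi=\one_{[-\rho,\rho]}/(2\rho)$, gives $\PP(|z|\le\rho)\le C\rho$ and
\[
\EE[z_\be^2\one_{|z|\le\rho}]=\frac{2\rho}{\sqrt{2\pi}}\Bigl(e_0^2+\ps{\Sigma e}e-\ps pe^2+O_*(|\be|^2)\Bigr)\ge\frac{c\rho}d|\dot\theta_\nu|^2 .
\]

Let $\mathcal E$ be the set of the points $x_0$ at which no other neuron is close, in the sense of Section \ref{pf-test}, and at which
\[
|z|\le\rho,\qquad|g|\ge d^{-7},\qquad|\nabla z|\ge c,\qquad|x_0|\le\tfrac32\sqrt d .
\]
If $l<L$, then $|J|\ge c$ very likely, by \eqref{lln}. So $\PP(|z|\le\rho,\ |g|<d^{-7})$ has average $O(\rho d^{-13/2})$ over the weights. If $l=L$, this event is empty for typical weights. By Markov's inequality and Proposition \ref{prop-geo}, passing from $\{|z|\le\rho\}$ to $\mathcal E$ removes a probability $O(\rho d^{-3})$. Hence
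\[
\EE[z_\be^2\one_{\mathcal E}]\ge c\rho\,d^{-1}|\dot\theta_\nu|^2 .
\]

Fix $x_0\in\mathcal E$. The hyperplane $\{z=0\}$ cuts the ball $|x-x_0|\le2\rho\sqrt d$ into two parts, each of conditional probability at least $c$. On each part, $D$ is affine with a bounded gradient. At $x_0$, these two affine functions differ by at least $c|g\dot z|-C\rho$. So
\[
\EE[\one_{\mathbb B}D^2\mid x_0]\ge cd^{-14}\dot z(x_0)^2-C\rho^2d .
\]
We integrate over $\mathcal E$ and sum over the neurons of the layer. This gives
\[
|\dot\theta_l|^2\le d^{18}\bigl(\rho^{-1}\|\one_{\mathbb B}D\|_2^2+|\dot\theta_{<l}|^2+\rho^2\bigr).
\]
The same inequality holds for the output layer, by Proposition \ref{prop-cov} applied to $h^L$. Induction on $l$ yields
\[
1\le d^{19(L+1)}\bigl(\rho^{-1}\|\one_{\mathbb B}D\|_2^2+\rho^2\bigr).
\]
We conclude by taking $\rho=d^{-10(L+1)}$.\qed

\subsection{Proof of Theorem \ref{thm-local}}\label{pf-local}

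Put $r=d^{-2C_1-7}$. Let $\theta_0$ be normalized, independent of the sample, and within $r$ of $\theta^*$. Set $\Xi(x)=\nabla_\theta f_{\theta_0}(x)$. Let $\mathcal N$ be the set of the inputs at which some $|z_\nu|$ is at most $rd$. Then $\PP(\mathcal N)\le d^5r$. On $\mathbb B\setminus\mathcal N$, all the parameters within $r$ of $\theta^*$ have the same activation pattern. For such parameters $\theta,\theta'$ and for $x\in\mathbb B$, we therefore have
\[
|f_\theta(x)-f_{\theta'}(x)-\ps{\Xi(x)}{\theta-\theta'}|\le C\sqrt d\,\bigl(r+\one_{\mathcal N}(x)\bigr)|\theta-\theta'| .
\]
Similarly, $|\Xi|\le C\sqrt d$ and $|\Xi-\nabla_\theta f_{\theta^*}|\le C\sqrt d\,(r+\one_{\mathcal N})$ on $\mathbb B$. The projectors on $\mathcal T_{\theta_0}$ and $\mathcal T_{\theta^*}$ differ by $O(r)$.

We combine this with Proposition \ref{prop-fisher}, and apply Chebyshev's inequality to the empirical Gram matrix of $\Xi$ and to the frequency of $\mathcal N$. For $N\ge d^C$, with probability at least $1-d^{-2}$,
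\begin{align}
\|\ps\Xi{\dot\theta}\|_N&\ge\tfrac14d^{-C_1}|\dot\theta|&&\text{for all }\dot\theta\in\mathcal T_{\theta_0},\label{emp1}\\
\|f_\theta-f_{\theta'}-\ps\Xi{\theta-\theta'}\|_N&\le\tfrac18d^{-C_1}|\theta-\theta'|&&\text{for all }\theta,\theta'\text{ within }r\text{ of }\theta^*.\label{emp2}
\end{align}

A parameter near $\theta_0$ can be rescaled into $\theta_0+\mathcal T_{\theta_0}$. To do so, go through the layers in order and divide each neuron by the inner product of its row with the corresponding row of $\theta_0$. This map and the normalization are $d^C$-Lipschitz in a ball of radius $d^{-C}$ around $\theta_0$. Take $\theta_0=\theta^*$ and rescale $\theta$ and $\theta'$ in this way. Then \eqref{emp1} and \eqref{emp2} give $|\theta-\theta'|\le8d^{C_1}\|f_\theta-f_{\theta'}\|_N$, and the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm-main}}\label{pf-main}

We use a bounded number of properties of typical weights. They hold together with probability at least $1-1/d$, and they do not involve the law of the labels.

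\medskip\noindent{\bf Approximate expectations.}
The procedure of Section \ref{sec-layer} uses polynomially many expectations $\EE[f\chi]$ and $\EE[\chi]$. Its guarantees persist when each of them has an error $d^{-B'}$, with $B'$ large in terms of $B$. Indeed:
\begin{itemize}
\item We define $P_\tau$ from the perturbed tensors. Then \eqref{filter} and Proposition \ref{prop-rest} hold with other constants, since their proofs use no spectral gap.
\item The global search tolerates errors $O_*(\alpha)$ on the tensors. A Newton step tolerates errors $\alpha d^{-2B}$ on $\Phi$, $D\Phi$ and $\Sigma$.
\item The test separates the values $d^{-5}$ and $cd^{-3}$, and its proof only needs $\ps{\Sigma u}u=1+O(1/d)$.
\item The decisions of Section \ref{pf-sign} have inverse polynomial margins, and its linear systems have polynomial condition numbers.
\end{itemize}

Each $\chi$ is a product of a bounded number of functions of the known layers, with polynomial Lipschitz constants. We estimate each expectation on a fresh batch of examples, with $y$ in place of $f$, with the estimated lower layers, and with the inputs restricted to $\mathbb B$. The bias is at most a fixed power of $d$ times the sum of $\delta$, the error on the lower layers, and $\exp(-d^c)$. The variance of one term is polynomial in $d$. So Chebyshev's inequality controls all the estimates with batches of polynomial size. The procedure commutes with permutations of the coordinates of $X$, so the order in which the lower neurons were found is irrelevant.

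It follows that for each $B$ there is $B^+\ge B$ with the following property. If the lower layers are known within $d^{-B^+}$ and $\delta\le d^{-B^+}$, then layer $l$ is recovered within $d^{-B}$ in polynomial time, with failure probability at most $d^{-2}$. We choose these exponents backwards, from $l=L$ to $l=1$. Using at most half of the examples, we obtain a normalized $\theta_0$ that is within any prescribed power of $1/d$ of $\theta^*$, after a permutation.

\medskip\noindent{\bf Final iteration.}
We use the second half of the examples, whose number we still denote by $N$, and the notation of Section \ref{pf-local}. Let $\theta^\sharp$ be the rescaling of $\theta^*$ that lies in $\theta_0+\mathcal T_{\theta_0}$. We may assume that $\theta_0$ and $\theta^\sharp$ are within $r/8$ of $\theta^*$. Define
\[
\theta_{k+1}=\theta_k+\operatorname*{argmin}_{\dot\theta\in\mathcal T_{\theta_0}}\|y-f_{\theta_k}-\ps\Xi{\dot\theta}\|_N .
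\]
Recall that $f=f_{\theta^\sharp}$. As long as $\theta_k$ is within $r$ of $\theta^*$, \eqref{emp1} and \eqref{emp2} give
\[
|\theta_{k+1}-\theta^\sharp|\le\tfrac12|\theta_k-\theta^\sharp|+16d^{2C_1}|\xi|,\qquad\xi=\frac1N\sum_{i:\,x_i\in\mathbb B}\Xi(x_i)\,(y_i-f(x_i)).
\]
By \eqref{noise}, $\EE|\xi|^2\le Cd(\delta^2+\varsigma^2/N)$. So $|\xi|\le d^2(\delta+\varsigma/\sqrt N)$ with probability at least $1-d^{-2}$. If the constant of the theorem is large, then $32d^{2C_1}|\xi|\le r/2$. By induction the iterates stay within $r$ of $\theta^*$, and
\[
|\theta_k-\theta^\sharp|\le2^{-k}r/4+32d^{2C_1}|\xi| .
\]
Both $\dist(\theta_k,\theta^*)$ and $\|f_{\theta_k}-f\|_2$ are at most a fixed power of $d$ times $|\theta_k-\theta^\sharp|$. We stop after $O(\log(d/\varepsilon))$ iterations. Each one is a linear least-squares problem, of cost $d^{O(1)}N$.\qed

\begin{thebibliography}{99}\small

\bibitem{ABGM} S.~Arora, A.~Bhaskara, R.~Ge and T.~Ma. Provable bounds for learning some deep representations. ICML, 2014.

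\bibitem{ATV} P.~Awasthi, A.~Tang and A.~Vijayaraghavan. Efficient algorithms for learning depth-2 neural networks with general ReLU activations. NeurIPS, 2021.

\bibitem{BJW} A.~Bakshi, R.~Jayaram and D.~Woodruff. Learning two layer rectified neural networks in polynomial time. COLT, 2019.

\bibitem{Barbier} J.~Barbier, F.~Camilli, M.-T.~Nguyen, M.~Pastore and R.~Skerk. Statistical physics of deep learning: optimal learning of a multi-layer perceptron near interpolation. arXiv:2510.24616.

\bibitem{BBM} J.~Bona-Pellissier, F.~Bachoc and F.~Malgouyres. Parameter identifiability of a deep feedforward ReLU neural network. arXiv:2112.12982.

\bibitem{BMB} J.~Bona-Pellissier, F.~Malgouyres and F.~Bachoc. Local identifiability of deep ReLU neural networks: the theory. NeurIPS, 2022.

\bibitem{CJM} N.~Carlini, M.~Jagielski and I.~Mironov. Cryptanalytic extraction of neural network models. CRYPTO, 2020.

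\bibitem{CGKM} S.~Chen, A.~Gollakota, A.~Klivans and R.~Meka. Hardness of noise-free learning for two-hidden-layer neural networks. NeurIPS, 2022.

\bibitem{CKM} S.~Chen, A.~Klivans and R.~Meka. Learning deep ReLU networks is fixed-parameter tractable. arXiv:2009.13512.

\bibitem{DG} A.~Daniely and E.~Granot. An exact poly-time membership-queries algorithm for extracting a three-layer ReLU network. ICLR, 2023.

\bibitem{DSVhard} A.~Daniely, N.~Srebro and G.~Vardi. Computational complexity of learning neural networks: smoothness and degeneracy. NeurIPS, 2023.

\bibitem{DSV} A.~Daniely, N.~Srebro and G.~Vardi. Most neural networks are almost learnable. NeurIPS, 2023. arXiv:2305.16508.

\bibitem{DDWZ} I.~Diakonikolas, J.~Diakonikolas, P.~Wang and N.~Zarifis. Learning positive linear combinations of ReLUs in fully polynomial time. arXiv:2610.32940.

\bibitem{GM} M.~Grillo and G.~Mont\'ufar. Most ReLU networks admit identifiable parameters. arXiv:2605.03601.

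\bibitem{Janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{JSA} M.~Janzamin, H.~Sedghi and A.~Anandkumar. Beating the perils of non-convexity: guaranteed training of neural networks using tensor methods. Preprint, 2015.

\bibitem{LL} A.~Liu and J.~Li. Clustering mixtures with almost optimal separation in polynomial time. STOC, 2022.

\bibitem{MSS} T.~Ma, J.~Shi and D.~Steurer. Polynomial-time tensor decompositions with sum-of-squares. FOCS, 2016.

\bibitem{ML} F.~Malgouyres and J.~Landsberg. Multilinear compressive sensing and an application to convolutional linear networks. \emph{SIAM J. Math. Data Sci.}, 1, 2019.

\bibitem{PL} M.~Phuong and C.~Lampert. Functional vs.\ parametric equivalence of ReLU networks. ICLR, 2020.

\bibitem{RK} D.~Rolnick and K.~Kording. Reverse-engineering deep ReLU networks. ICML, 2020.

\bibitem{SST} A.~Sankar, D.~Spielman and S.-H.~Teng. Smoothed analysis of the condition numbers and growth factors of matrices. \emph{SIAM J. Matrix Anal. Appl.}, 28, 2006.

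\bibitem{SS} T.~Schramm and D.~Steurer. Fast and robust tensor decomposition with applications to dictionary learning. COLT, 2017.

\bibitem{SG} P.~Stock and R.~Gribonval. An embedding of ReLU networks and an analysis of their identifiability. \emph{Constr. Approx.}, 57, 2023.

\bibitem{Tang} J.~Tang, Q.~Chen, S.~Ding and C.~Fang. Beyond overparameterization: provable learning of input-convex multi-layer polynomial networks with active queries. arXiv:2610.04999.

\bibitem{Tropp} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 2012.

\bibitem{Ver} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{Zheng} Z.~Zheng. Polynomial learning of positive ReLU networks under Gaussian inputs. arXiv:2610.25116.

\bibitem{Zhong} K.~Zhong, Z.~Song, P.~Jain, P.~Bartlett and I.~Dhillon. Recovery guarantees for one-hidden-layer neural networks. ICML, 2017.

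\end{thebibliography}
\end{document}
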